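\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Explore}{\textsf{Explore}}
\newcommand{\rk}{\operatorname{rank}}

\title{\textbf{Which properties of \emph{general graphs} are testable with one-sided error?\\ (Unfolding the forbidden subgraphs)}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Czumaj and Sohler characterized the properties of planar graphs that can be tested with one-sided error and a constant number of random neighbor queries. They left the case of general graphs open. Characterizations have since been found for classes of bounded expansion and of bounded degeneracy. We give one that makes \emph{no assumption on the input graph}. The tester may sample random neighbors and random edges; without edge samples, no nontrivial monotone property of general graphs is testable.

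To every graph $H$ we associate finitely many explicit tree-like graphs, its \emph{unfoldings}. A property is testable with one-sided error \emph{if and only if} every graph far from it contains a small forbidden subgraph, and so does every unfolding of a small forbidden subgraph.

For a finite family $\HH$ of forbidden subgraphs we obtain a decidable dichotomy that also covers \emph{two-sided error}. Either $\HH$-freeness has a one-sided error tester with $\operatorname{poly}(1/\eps)$ queries, or every tester needs $n^{\Omega(1)}$ queries. The same method shows that a subgraph-closed class admits $n^{o(1)}$-query testers for all $H$-freeness properties exactly when it is nowhere dense.
\end{abstract}

\section{Introduction}

A property tester inspects a small part of a graph and must tell graphs that have a property $\PP$ from graphs that are far from having it. A basic goal of the area is to describe the \emph{testable} properties, those for which the number of queries does not depend on the size of the graph. In the dense graph model of Goldreich, Goldwasser and Ron \cite{GGR} this goal has been reached for both one-sided and two-sided error \cite{AS,AFNS}. In the bounded degree model \cite{GR}, every property of hyperfinite graphs is testable \cite{NS}, and the monotone and hereditary properties testable with one-sided error have been characterized \cite{IKN}.

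For \emph{general graphs} \cite{PR,KKR}, which may be sparse and still have large degrees, the known characterizations all restrict the input. Czumaj and Sohler \cite{CS}, building on the bipartiteness tester of \cite{CMOS}, treated planar and minor-free inputs. They showed that a property is testable there with one-sided error by random neighbor queries exactly when it reduces to finitely many forbidden subgraphs. Esperet and Norin \cite{EN} deduced that all monotone properties of minor-free graphs are testable. Humeau et al.\ \cite{HKMPV} extended the testability of $H$-freeness to classes of bounded expansion. The most general characterization we know of is that of Lachish, Levi, Newman and Reidl \cite{LLNR}, for one-sided error on graphs of bounded degeneracy. The concluding section of \cite{CS} poses the problem for general graphs. We solve it for one-sided error, with random edge queries added to the oracle.

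\paragraph{Testing for forbidden subgraphs.}
Outside classes of bounded expansion, a graph may be full of copies of $H$ that no local search can find. This happens for triangles in general graphs \cite{AKKR}, and for $4$-cycles already in graphs of bounded degeneracy \cite{ELR}. On the other hand, Chen and Yoshida \cite{CY} showed that forests can be found in any graph, given random edges and random neighbors. Families of forbidden graphs cannot be treated one member at a time. For instance, $C_4$-freeness is not testable, but it becomes testable if we also forbid a star, because hiding a $4$-cycle requires vertices of high degree. A characterization therefore has to list all the ways in which copies of $H$ can be hidden, and say what a tester sees in each case. We show that the list is finite and explicit.

\subsection{Basic notation}

All graphs are simple. The input graph $G$ has vertex set $[n]$ and $m\ge1$ edges. A \emph{pattern} is a finite graph with at least one edge and no isolated vertices. For a pattern $H$ we write $h=|V(H)|$. Subgraphs need not be induced.

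\subsubsection{Property testing and $\HH$-freeness}

A \emph{property} $\PP$ is a family of graphs closed under isomorphism, and $\PP_n$ is the set of its members with $n$ vertices. The graph $G$ is \emph{$\eps$-far} from $\PP$ if more than $\eps m$ edges must be inserted or deleted to reach $\PP_n$; here $0<\eps<1$. A \emph{tester} accepts graphs in $\PP$ and rejects $\eps$-far graphs, each with probability at least $\frac23$. It has \emph{one-sided error} if it never rejects a graph in $\PP$. A property is \emph{testable} if it has a tester whose number of queries is bounded by a function of $\eps$.

A graph is \emph{$\HH$-free} if it contains no member of $\HH$. By a \emph{monotone property} we mean $\HH$-freeness for a finite or infinite family $\HH$ of patterns. For an arbitrary property, a \emph{witness for $\PP_n$} is a pattern contained in no graph of $\PP_n$. The next notion is that of \cite{CS}, without the planarity assumption.

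\begin{definition}[Semi-subgraph-freeness]
A property $\PP$ is \emph{semi-subgraph-free} if for every $\eps$ there is $s=s(\eps)$ such that, for every $n$, every $n$-vertex graph that is $\eps$-far from $\PP$ contains a witness for $\PP_n$ with at most $s$ edges.
\end{definition}

\subsubsection{Oracle access model: random edges and random neighbors}

The tester is given $n$ and $\eps$. An \emph{edge query} returns a uniformly random edge of $G$. A \emph{neighbor query} names a vertex that appeared in an earlier answer and returns a uniformly random neighbor of it. All answers are independent. Section~\ref{sec:oracles} discusses other oracles.

\subsubsection{Profiles and unfoldings}

Imagine many edge-disjoint copies of $H$ in $G$. It may happen that the vertex playing the role $a\in V(H)$ in a copy determines the vertex playing the role $x$. A profile records these dependencies. An extra role $*$ stands for knowing nothing about the copy.

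\begin{definition}[Profile]
The \emph{roles} of a pattern $H$ are its vertices and the symbol $*$. A \emph{profile} $F$ of $H$ is a reflexive and transitive relation ``$a$ \emph{determines} $x$'' on the roles such that
\begin{enumerate}
\item[(i)] every role determines $*$, and
\item[(ii)] a role that determines both ends of some edge of $H$ determines all roles.
\end{enumerate}
A role is \emph{light} if it determines all roles, and \emph{heavy} otherwise.
\end{definition}

Let $\TT_H$ be the following infinite rooted tree. The root has role $*$ and has countably many children of each role $x\in V(H)$. A node of role $x\in V(H)$ has countably many children of each role $y$ with $xy\in E(H)$.

\begin{definition}[Unfolding]
Two nodes of $\TT_H$ with the same role $x$ are \emph{merged} if the role of every node on the path between them determines $x$. This is an equivalence relation. The \emph{unfolding} $U(H,F)$ is the simple graph obtained from $\TT_H$ by deleting the root and identifying merged nodes.
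\end{definition}

A \emph{subtree} will always be a finite subtree $T$ of $\TT_H$ containing the root, and $U_T$ denotes its image in $U(H,F)$. Every finite subgraph of $U(H,F)$ lies in some $U_T$.

If all roles are light, then $U(H,F)=H$. If each role determines only itself and $*$, then $U(H,F)$ is a forest. For the $4$-cycle $abcd$ with $b,d$ light, the unfolding is $K_{2,\infty}$ if $*$ is heavy and determines $a$ and $c$. It is a forest of once-subdivided, infinitely branching trees if neither of $a,c$ determines the other.

\begin{definition}[Closure under unfolding]
A property $\PP$ is \emph{closed under unfolding} if for every pattern $H$ there is an integer $\ell$ with the following property. Whenever $n\ge\ell$ and $H$ is a witness for $\PP_n$, every unfolding of $H$ contains a witness for $\PP_n$ with at most $\ell$ edges.

A \emph{hard pair} for a family $\HH$ is a pattern $H\in\HH$ together with a profile $F$ such that $U(H,F)$ is $\HH$-free.
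\end{definition}

Observe that $\HH$-freeness is closed under unfolding if and only if $\HH$ has no hard pair. Indeed, a pattern on at most $n$ vertices is then a witness exactly when it contains a member of $\HH$. Moreover, a profile of a pattern restricts to a profile of any subpattern, and the unfolding of the subpattern is a subgraph of that of the pattern.

\subsection{Our results}

Our main result is the following characterization.

\begin{theorem}\label{thm:char}
A property of general graphs is testable with one-sided error if and only if it is semi-subgraph-free and closed under unfolding.
\end{theorem}

For finitely many forbidden subgraphs we obtain a dichotomy, in which two-sided error does not help.

\begin{theorem}\label{thm:dich}
Let $\HH$ be a finite family of patterns.
\begin{enumerate}
\item[(a)] If $\HH$ has no hard pair, then $\HH$-freeness is testable in general graphs with one-sided error and $\operatorname{poly}(1/\eps)$ queries.
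\item[(b)] If $\HH$ has a hard pair, then there are $\eps,c>0$ such that, for all large $n$, every tester for $\HH$-freeness makes at least $n^c$ queries, even with two-sided error.
\end{enumerate}
It is decidable, given $\HH$, which case holds.
\end{theorem}

For infinite families, two-sided error can help only if small witnesses do not exist.

\begin{theorem}\label{thm:two}
A monotone property of general graphs is testable with one-sided error if and only if it is semi-subgraph-free and testable with two-sided error.
\end{theorem}

Section~\ref{sec:hosts} applies the method to restricted inputs. It gives the two-sided dichotomy for graphs of bounded degeneracy. It also shows that a subgraph-closed class has $n^{o(1)}$-query testers for all $H$-freeness properties if and only if it is nowhere dense.

\begin{example}
Every pattern has an unfolding that is a forest, and every unfolding of a forest $H$ contains $H$. Hence $H$-freeness is testable if and only if $H$ is a forest. More generally, every nontrivial monotone property that is testable with one-sided error excludes some forest.

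Now let $S$ be a tree and $\HH=\{C_4,S\}$. If a profile of the cycle $abcd$ has two adjacent heavy vertices, its unfolding contains every tree. Otherwise we may assume that $b$ and $d$ are light. If one of $a,c$ determines the other, the unfolding contains $C_4$. If not, it is the subdivided forest described above. So $\{C_4,S\}$-freeness is testable if and only if any two vertices of degree at least $3$ in $S$ are at even distance.
\end{example}

\subsubsection{Overview: Every testable property is closed under unfolding}

Each profile $F$ is realized by a \emph{product graph}. The copies of $H$ in it are indexed by vectors, and each vertex remembers only some coordinates of its vector. A neighbor query resamples the forgotten coordinates. Until some value is drawn twice, the tester sees a subgraph of $U(H,F)$. A one-sided tester must therefore find its witness in $U(H,F)$.

\subsubsection{Overview: Finding an unfolding in an arbitrary graph}

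The converse says that the product graphs are the only obstacles. Take any large family of edge-disjoint copies of $H$ in $G$. If the vertex in role $x$ can often be guessed from the vertex in role $a$, we keep only the copies for which the guess is right. After at most $h^2$ such steps, each role either determines another role or leaves it almost unpredictable. This defines a profile. A tree-indexed random walk through the remaining copies then identifies two nodes, with high probability, exactly when they are merged.

\subsubsection{Overview: Two-sided error}

Here we need a finite $\HH$-free graph that looks like the unfolding. We split the product graph into pieces at its heavy vertices and keep each piece with a small probability. A tester cannot notice this as long as all heavy vertices keep large degree. For an arbitrary hard pair we cannot show that the sparsified graph is close to $\HH$-free. However, if it is not, then the upper bound argument, applied inside it, yields a new hard pair whose profile has fewer levels. So the construction succeeds for a hard pair with the fewest levels.

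\subsubsection{Remarks on the oracle and on earlier techniques}\label{sec:oracles}

Some access to random edges is unavoidable. Without it, a clique on $O(\sqrt n)$ vertices among isolated vertices cannot be found, even if distance is measured in units of $n$; this example is from \cite{CS}. On graphs of bounded degeneracy our testers for finite families do not need edge queries (Remark~\ref{rem:original}).

For monotone properties, our one-sided lower bound survives degree queries and access to adjacency lists (Remark~\ref{rem:degree}). We do not prove the two-sided lower bound with degree queries, and we do not treat queries that ask whether two given vertices are adjacent.

Packing colored copies of $H$ and pruning them until they agree at their vertices is an idea of \cite{CMOS,CS}. Our pruning lemma is close in spirit to F\"uredi's form of the delta-system method \cite{Fur}. Tree-indexed Markov chains are familiar from work on Sidorenko's conjecture \cite{Sze}. The use of high-degree vertices to hide subgraphs appears in \cite{ELR,LLNR}, and the interplay between the members of a forbidden family is studied in \cite{LLNR}.

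\subsection{Organization of the paper}

Section~\ref{sec:nec} proves the necessary condition in Theorem~\ref{thm:char}. Section~\ref{sec:find} presents and analyzes the tester, and Section~\ref{sec:complete} completes the proofs of Theorems~\ref{thm:char} and~\ref{thm:dich}(a). Section~\ref{sec:two} treats two-sided error, and Section~\ref{sec:hosts} treats restricted classes of inputs.

\section{Every testable property is closed under unfolding}\label{sec:nec}

\subsection{Product graphs}

Fix a pattern $H$ and a profile $F$. Mutual determination splits the heavy roles into at most $h+1$ \emph{classes}. A role $x$ \emph{records} a class $C$ if the roles in $C$ do not determine $x$. Light roles record every class, and $*$ records none. We use two facts.
\begin{enumerate}
\item[(F1)] A role $a$ determines $x$ if and only if $a$ records every class that $x$ records.
\item[(F2)] Every class is recorded by at least one end of every edge of $H$.
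\end{enumerate}
The forward direction of (F1) is transitivity. Conversely, if $a$ does not determine $x$, then $a$ is heavy, and its class is recorded by $x$ but not by $a$. Fact (F2) restates condition (ii) of a profile.

Say that $a$ \emph{strictly determines} $x$ if $a$ determines $x$ but $x$ does not determine $a$. The \emph{rank} of a heavy role $c$, and of its class, is the largest length $j$ of a sequence $c=c_1,\dots,c_j$ of heavy roles, each strictly determining the one before. The \emph{height} of $F$ is the largest rank, or $0$ if there are no heavy roles.

Put $e(j)=(h+2)^{j-1}$. Define integers $\nu_C$, in order of increasing rank, by
\[
\sum_{C'\text{ determines }C}\nu_{C'}=e(\rk C).
\]
At most $h$ classes strictly determine $C$, and all have smaller rank. By induction, $1\le\nu_C\le e(\rk C)$.

For an integer $N$ let $\Omega=\prod_C[N^{\nu_C}]$. For $z\in\Omega$ let $z|_x$ be the restriction of $z$ to the classes recorded by $x$. The \emph{product graph} $G_N=G_N(H,F)$ has a vertex $(x,z|_x)$ of role $x$ for each $x\in V(H)$ and $z\in\Omega$. For each $z\in\Omega$ and $xy\in E(H)$ it has an edge between $(x,z|_x)$ and $(y,z|_y)$.

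By (F2) an edge determines $z$. So $G_N$ is the union of $|\Omega|$ edge-disjoint copies of $H$. It is therefore $\eps_H$-far from every property all of whose $n$-vertex members are $H$-free, where $\eps_H=1/(2|E(H)|)$. This remains true after adding isolated vertices. A vertex of role $a$ lies in $d_a$ of the copies, where
\begin{equation}\label{eq:deg}
d_a=1\ \text{ if $a$ is light},\qquad d_a=N^{e(\rk a)}\ \text{ if $a$ is heavy}.
\end{equation}
We think of $*$ as the role of a dummy vertex that lies in all copies, so that $d_*=|\Omega|$ agrees with \eqref{eq:deg}.

\subsection{What a tester sees in a product graph}

Let $T$ be a subtree whose nodes are ordered so that parents precede children. Let $\varphi$ map the non-root nodes of $T$ to vertices of $G_N$, preserving roles and adjacency. We call $\varphi$ \emph{fresh} if the following holds. Whenever a node records a class $C$ and its parent does not, the $C$-coordinate of its image differs from the $C$-coordinates of the images of all earlier nodes that record $C$.

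\begin{lemma}\label{lem:fresh}
If $\varphi$ is fresh, then two nodes have the same image if and only if they are merged. In particular, the image of $T$ is isomorphic to $U_T$.
\end{lemma}

\begin{proof}
The nodes that record a class $C$ induce a forest in $T$. Adjacent vertices of $G_N$ agree on the coordinates that both record, so the $C$-coordinate is constant on each component of this forest. The top node of each component receives a new value, so different components have different values. Thus two nodes of role $x$ have the same image exactly when every node between them records every class that $x$ records. By (F1), this means that they are merged.
\end{proof}

\begin{theorem}\label{thm:nec}
If $\PP$ is testable with one-sided error, then it is semi-subgraph-free and closed under unfolding.
\end{theorem}

\begin{proof}
Suppose that the edges revealed in a run do not form a witness for $\PP_n$. Since $\PP_n$ is closed under relabeling, some graph in $\PP_n$ contains these very edges. On that graph the same answers have positive probability. So, almost surely, a one-sided tester rejects only after revealing a witness. This gives semi-subgraph-freeness with $s(\eps)=q(\eps)$, the query complexity.

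Now fix $H$ and $F$, and let $q=q(\eps_H)$ and $N=8(h+1)q^2$. Let $n\ge|V(G_N)|$ be such that $H$ is a witness for $\PP_n$. Run the tester on $G_N$, padded with isolated vertices. It rejects with probability at least $\frac23$.

Record the run as a subtree $T$ with a map $\varphi$. An edge query adds a child of the root and a child of that child. A neighbor query at $v$ adds a child to the first node mapped to $v$. Whenever a new node records a class that its parent does not, the corresponding coordinate is uniform on a set of size at least $N$, given the past. There are at most $2q$ non-root nodes. So $\varphi$ fails to be fresh with probability at most $(h+1)(2q)^2/N=\frac12$.

With positive probability, then, the tester rejects and $\varphi$ is fresh. By Lemma~\ref{lem:fresh}, $U(H,F)$ contains a witness for $\PP_n$ with at most $q$ edges. As $H$ has finitely many profiles, the theorem follows.
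\end{proof}

\section{Finding an unfolding in an arbitrary graph}\label{sec:find}

All our testers repeat the following procedure, a version of the canonical exploration of \cite{CS}. For $t\ge2$ it makes at most $2t^t$ queries.

\begin{center}
\fbox{\begin{minipage}{0.9\linewidth}
\Explore$(t)$: Take the complete $t$-ary tree of depth $t$.
\begin{itemize}
\item Assign to each child of the root a random end of a random edge of $G$.
\item Going down the tree, assign to every other node a random neighbor of the vertex of its parent.
\item Return the graph formed by all revealed edges.
\end{itemize}
\end{minipage}}
\end{center}

\subsection{Regular families of copies}

A \emph{colored family} is a nonempty set $\QQ$ of edge-disjoint copies of $H$ in $G$ in which every vertex of $G$ plays at most one role. Color the vertices of $G$ by $V(H)$ at random and keep the correctly colored copies. This shows that any $k\ge1$ edge-disjoint copies include a colored family of size at least $h^{-h}k$.

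Write $Q(x)$ for the vertex of role $x$ in $Q\in\QQ$, and let $Q(*)$ be a dummy vertex common to all copies. Let $d(v)$ be the number of copies containing $v$. For a role $a$ and $x\in V(H)$ put
\[
g(x\mid a)=\frac1{|\QQ|}\sum_v\max_w\bigl|\{Q\in\QQ: Q(a)=v,\ Q(x)=w\}\bigr|.
\]
This is the best probability of guessing $Q(x)$ from $Q(a)$ for a uniformly random $Q$.

Say that $a$ \emph{determines} $x$ in $\QQ$ if $Q(x)$ is a function of $Q(a)$. This relation is a profile, because the two ends of an edge identify the copy. We call it \emph{the profile of $\QQ$}.

\begin{definition}[Regular family]
A colored family is \emph{$\theta$-regular} if $g(x\mid a)\le\theta$ whenever $a$ does not determine $x$.
\end{definition}

\begin{lemma}\label{lem:reg}
Let $0<\delta_0,\lambda\le1$, and let $\QQ_0$ be a colored family with $|\QQ_0|\ge\delta_0m$. There are a number $\delta$ with $(\lambda\delta_0)^{2^{h^2}}\le\delta\le\delta_0$ and a $\lambda\delta$-regular family $\QQ\subseteq\QQ_0$ with $|\QQ|\ge\delta m$.
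\end{lemma}

\begin{proof}
Start with $\QQ=\QQ_0$ and $\delta=\delta_0$. Suppose that $a$ does not determine $x$ and $g(x\mid a)>\lambda\delta$. For each $v$ choose a maximizing $w$ in the definition of $g$. Among the copies with $Q(a)=v$, keep only those with $Q(x)=w$. At least $\lambda\delta^2m$ copies remain, and we replace $\delta$ by $\lambda\delta^2$.

Now $a$ determines $x$, and this persists in all subfamilies. There are $h^2$ pairs $(a,x)$ with $x\in V(H)$ and $a\ne x$, so the process stops after at most $h^2$ steps. Each step squares $\lambda\delta$.
\end{proof}

\subsection{Random exploration of a regular family}

\begin{lemma}\label{lem:embed}
Let $t\ge2$ and $0<\delta\le1$. Let $\QQ$ be a $\frac1{2t^2}$-regular family with profile $F$ and $|\QQ|\ge\delta m$. For every subtree $T$ with at most $t$ nodes, the output of \Explore$(t)$ contains a copy of $U_T\subseteq U(H,F)$ with probability at least $\frac12\left(\frac{\delta}{8t}\right)^t$.
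\end{lemma}

\begin{proof}
We first study an ideal exploration that stays inside $\QQ$. It assigns a vertex $\varphi(u)$ to each node $u$ of $T$ and a copy to each edge of $T$. The root gets the dummy vertex. For a node $u$ of role $y$ with parent $u'$, choose a uniformly random copy $Q$ containing $\varphi(u')$. Put $Q$ on the edge $u'u$ and set $\varphi(u)=Q(y)$.

Every consistent assignment has probability
\[
\frac1{|\QQ|}\prod_{w\in V(T)}d(\varphi(w))^{1-\deg_T(w)}.
\]
This expression does not single out the root. So we get the same distribution by starting at any node $w$: let $\varphi(w)$ be the vertex of the appropriate role in a uniformly random copy, and proceed outwards from $w$ by the same rule.

\emph{Merged nodes have the same image.} Let the two nodes have role $x$. Consecutive copies along the path between them share a vertex whose role determines $x$. Hence all these copies have the same vertex of role $x$.

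\emph{Other nodes rarely have the same image.} Nodes with different roles never do, since $\QQ$ is colored. Let $u,v$ have role $x$ and not be merged. Walking from $u$ to $v$, let $w$ be the first node whose role $a$ does not determine $x$. Let $Q$ be the copy on the edge by which we enter $w$. As in the previous paragraph, $Q(x)=\varphi(u)$. Start the process at $w$. Given $\varphi(w)$, the copy $Q$ is uniform among the copies containing $\varphi(w)$, and it is independent of $\varphi(v)$. Therefore
\[
\Pr[\varphi(u)=\varphi(v)]\le g(x\mid a)\le\frac1{2t^2}.
\]
By a union bound, $\varphi$ induces an embedding of $U_T$ in $G$ with probability at least $\frac34$.

\emph{Passing to the real exploration.} Call a vertex $v$ of $G$ \emph{poor} if $d(v)<\frac\delta{8t}\deg_G(v)$. A fixed non-root node is mapped to a poor vertex with probability at most
\[
\sum_{v\text{ poor}}\frac{d(v)}{|\QQ|}\le\frac{\delta}{8t}\cdot\frac{2m}{\delta m}=\frac1{4t}.
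\]
So with probability at least $\frac12$, the map $\varphi$ embeds $U_T$ and avoids poor vertices.

Fix such a map, and view $T$ as part of the tree used by \Explore$(t)$. A child of the root is mapped to $v$ with probability $d(v)/|\QQ|$ in the ideal exploration, and with probability at least $d(v)/(2m)$ in the real one. A step from $v$ along a given edge of a copy has probability $1/d(v)$ in the ideal exploration, because the copies are edge-disjoint. It has probability $1/\deg_G(v)$ in the real one. In both cases the real probability is at least $\delta/(8t)$ times the ideal one. Multiplying over the nodes and summing over the maps gives the bound.
\end{proof}

\section{Completing the proofs of Theorems \ref{thm:char} and \ref{thm:dich}(a)}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Necessity is Theorem~\ref{thm:nec}. Conversely, let $\PP$ be semi-subgraph-free and closed under unfolding. Fix $\eps$ and put $s=s(\eps/2)$. Let $\ell$ serve in the definition of closure for all patterns with at most $s$ edges.

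Up to isomorphism there are finitely many triples $(H,F,W)$ in which $H$ has at most $s$ edges, $F$ is a profile of $H$, and $W$ is a pattern in $U(H,F)$ with at most $\ell$ edges. Choose $t\ge2$ so that, for each triple, $W$ has a copy in $U_T$ for some subtree $T$ with at most $t$ nodes. The tester runs \Explore$(t)$ a constant number of times, and rejects if the revealed edges contain a witness for $\PP_n$. It never rejects a graph in $\PP$.

Let $G$ be $\eps$-far from $\PP$. If $n<\ell$, then constantly many runs reveal all of $G$ with probability at least $\frac23$, and $G$ contains a witness. So let $n\ge\ell$.

Take a maximal set of edge-disjoint witnesses in $G$ with at most $s$ edges each. It has at least $\eps m/(2s)$ members. Otherwise, deleting their edges would leave a graph that has an edge but no such witness. That graph would not be $\eps/2$-far from $\PP$, and then $G$ would not be $\eps$-far.

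Hence one witness $H$ has a colored family of size at least $\delta_0m$, where $\delta_0>0$ depends only on $\eps$ and $s$. Apply Lemma~\ref{lem:reg} with $\lambda=1/(2t^2)$, and let $F$ be the profile of the resulting family. By closure, some $U_T\subseteq U(H,F)$ with at most $t$ nodes in $T$ contains a witness. By Lemma~\ref{lem:embed}, each run finds a witness with probability bounded below independently of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}(a) and of decidability]
Suppose that $\HH$ has no hard pair. Choose $t\ge2$ so that, for every $H\in\HH$ and every profile of $H$, some $U_T$ with at most $t$ nodes in $T$ contains a member of $\HH$. This $t$ does not depend on $\eps$. If $G$ is $\eps$-far from $\HH$-free, then a maximal packing gives a colored family of $\Omega(\eps m)$ copies of some $H\in\HH$. By Lemmas~\ref{lem:reg} and~\ref{lem:embed}, one run of \Explore$(t)$ finds a member of $\HH$ with probability $\Omega(\eps^{O(1)})$. So $\operatorname{poly}(1/\eps)$ runs suffice.

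For decidability, we must decide for given $H,F,H'$ whether $U(H,F)$ contains $H'$. A copy of $H'$ is exhibited by $2|E(H')|$ nodes. So we may keep only $2|E(H')|$ children of each role at every node, which leaves a finitely branching regular tree. Being merged is definable in monadic second-order logic on this tree, and hence so is the existence of the copy. The monadic second-order theory of such a tree is decidable by Rabin's theorem \cite{Rab}.
\end{proof}

\section{Two-sided error}\label{sec:two}

In this section $\HH$ is a finite or infinite family of patterns that has a hard pair. We fix a hard pair $(H,F)$ of \emph{minimum height}. The role $*$ is heavy, since otherwise all roles would be light and $U(H,F)=H$. We use the product graph $G_N=G_N(H,F)$.

\subsection{Pieces and traces}

Partition $E(H)$ into \emph{parts}. An edge with two heavy ends is a part by itself. For each component of the subgraph induced by the light vertices, the edges meeting that component form a part. The \emph{piece} $(K,z)$, of \emph{type} $K$, is the image of the part $K$ in the copy indexed by $z\in\Omega$. The pieces partition the edges of $G_N$, and each light vertex lies in exactly one piece.

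We regard $*$ as a vertex of every part, and the dummy vertex as a heavy vertex of every piece. A heavy vertex of role $a$ then lies in $d_a$ pieces of each type that contains $a$.

A \emph{trace} is a sequence of pieces $(K_i,z^i)$, $i=1,\dots,k$, each with an \emph{anchor}. The anchor of the $i$th piece is either the dummy vertex, or a heavy vertex that it shares with a specified earlier piece $j_i$. Let $a_i$ be the role of the anchor. The \emph{shape} $\sigma$ of the trace consists of the $K_i$, the $a_i$ and the $j_i$. In $G_N$ there are exactly
\[
d(\sigma)=\prod_{i=1}^k d_{a_i}
\]
traces of shape $\sigma$. A trace is \emph{fresh} if, for every $i$ and every class $C$ not recorded by $a_i$, the value $z^i_C$ differs from $z^1_C,\dots,z^{i-1}_C$.

\begin{lemma}\label{lem:trace}
The union of the pieces of a fresh trace is isomorphic to a subgraph of $U(H,F)$, and so it is $\HH$-free. Which of its vertices coincide depends only on the shape.
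\end{lemma}

\begin{proof}
We traverse the pieces in order, building a subtree and a map. Enter each piece from a node mapped to its anchor. If the piece has light vertices, step to one of them and then traverse all edges of the piece by steps that start at light vertices. Otherwise the piece is a single edge, and we traverse it; this takes two steps if the anchor is the dummy vertex.

Steps from light vertices record no new class. Every other step in the $i$th piece newly records only values $z^i_C$ with $C$ not recorded by $a_i$, and each such value is newly recorded only once. So the map is fresh. The subtree can be chosen to depend only on the shape, and Lemma~\ref{lem:fresh} applies.
\end{proof}

\subsection{Balanced subgraphs are indistinguishable}

A union $G'$ of pieces is \emph{$(p,\gamma)$-balanced} if the following holds for every heavy vertex $v$ of $G_N$, including the dummy vertex. Let $a$ be the role of $v$, and let $K$ be any part containing $a$.
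\begin{enumerate}
\item[(B1)] The number of pieces of type $K$ in $G'$ that contain $v$ lies between $(1-\gamma)pd_a$ and $(1+\gamma)pd_a$.
\item[(B2)] For every class $C$ not recorded by $a$, at most $\gamma pd_a$ of these pieces have any given $C$-coordinate.
\end{enumerate}
The graph $G_N$ itself is $(1,\gamma)$-balanced for every $\gamma\ge1/N$.

\begin{lemma}\label{lem:ind}
Let $n\ge|V(G_N)|$. For every algorithm making $q$ queries there is a number $\alpha$ with the following property. Let $G'$ be $(p,\gamma)$-balanced, and let $G''$ be obtained from it by deleting a set $X$ of at most $\eta p|\Omega|$ pieces. Pad $G''$ to $n$ vertices and name the vertices by a random permutation. Then the algorithm accepts with probability within $(h+3)q^2\gamma+q\eta$ of $\alpha$.
\end{lemma}

\begin{proof}
We strengthen the oracle. It returns the whole piece containing the sampled edge, with its type and the names and roles of its vertices. Queries at light vertices are then unnecessary, and an edge query is a query at the dummy vertex. So we may assume that the algorithm makes exactly $q$ queries, all at heavy vertices. The answers form a trace, in which $j_i$ is the first piece containing the queried vertex.

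Let $w(K,a)$ be the number of edges of $K$ at $a$, with $w(K,*)=|K|$, and let $w(a)=\sum_Kw(K,a)$. Consider an \emph{ideal experiment} that involves no graph. A query at a vertex of role $a$ gets a piece of type $K$ with probability $w(K,a)/w(a)$. Vertices coincide as they do in a fresh trace of the current shape, and new vertices get random unused names. Let $\alpha$ be the acceptance probability in this experiment.

Fix the coins of the algorithm and a transcript of the ideal experiment, with shape $\sigma$. In $G''$, a query at a vertex of role $a$ returns a given incident piece of type $K$ with probability at least
\[
\frac{w(K,a)}{w(a)\,(1+\gamma)pd_a},
\]
by (B1). Given a fresh trace of shape $\sigma$, the names have the same distribution as in the ideal experiment, by Lemma~\ref{lem:trace}. So the probability of the transcript on $G''$ is at least its ideal probability times
\begin{equation}\label{eq:ratio}
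\frac{\text{number of fresh traces of shape $\sigma$ in $G''$}}{(1+\gamma)^qp^qd(\sigma)}.
\end{equation}

We may assume $(h+3)q^2\gamma<1$. Build a fresh trace in $G'$ piece by piece. At step $i$, at most $(h+1)q$ coordinate values are excluded. By (B1) and (B2), at least $(1-(h+2)q\gamma)pd_{a_i}$ choices remain. So $G'$ has at least $(1-(h+2)q^2\gamma)p^qd(\sigma)$ fresh traces of shape $\sigma$.

Next we count the traces of shape $\sigma$ in $G'$ whose $i$th piece is in $X$. The links from $l$ to $j_l$ form a forest on $\{1,\dots,q\}$. Each of its trees has exactly one index anchored at the dummy vertex. Choose the $i$th piece first, in at most $\eta pd_*$ ways, and extend outwards in its tree. By (B1), crossing the link between $l$ and $j_l$ in either direction gives at most $(1+\gamma)pd_{a_l}$ choices. Count the other trees from their first pieces. The total is at most $\eta(1+\gamma)^qp^qd(\sigma)$.

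Summing over $i$, the ratio \eqref{eq:ratio} is at least $1-(h+3)q^2\gamma-q\eta$. This holds for every ideal transcript. So the two distributions of transcripts are within total variation distance $(h+3)q^2\gamma+q\eta$.
\end{proof}

\subsection{A balanced subgraph with few forbidden copies}

The next lemma is the only place where we use the minimality of the height.

\begin{lemma}\label{lem:sparse}
For every $s$ there is $\beta\in(0,\frac12)$ such that the following holds for all large $N$. Put $D=N^\beta$, $p=D/N$ and $\gamma=D^{-1/3}$. Then $G_N$ has a $(p,\gamma)$-balanced subgraph $G'$ in which every set of edge-disjoint copies of members of $\HH$ with at most $s$ edges has size less than $p|\Omega|/D$.
\end{lemma}

\begin{proof}
There are finitely many pairs $(H',F')$ with $H'\in\HH$ and $|E(H')|\le s$. Choose $t\ge2$ so that each of them that is not hard has a subtree $T$ with at most $t$ nodes for which $U_T$ contains a member of $\HH$. Implied constants below depend on $H$, $s$ and $t$, but not on $\beta$ or $N$.

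Let $G'$ keep each piece independently with probability $p$. By \eqref{eq:deg}, $pd_a\ge D$ for every heavy role $a$. The expected count in (B2) is at most $pd_a/N\le\gamma pd_a/6$. By Chernoff bounds, each of the $N^{O(1)}$ conditions (B1) and (B2) fails with probability at most $2\exp(-D^{1/3}/3)$. So $G'$ is balanced with probability $1-o(1)$.

\begin{claim}\label{cl:blind}
With probability $1-o(1)$, the graph $G'$ is such that the output of \Explore$(t)$ on $G'$ contains a member of $\HH$ with probability at most $N^{-1/2}$.
\end{claim}

\begin{proof}
Call a trace \emph{bad} if its pieces are distinct and it is not fresh. Put
\[
B=\sum_\sigma\frac{\text{number of bad traces of shape $\sigma$ in $G'$}}{p^{|\sigma|}d(\sigma)},
\]
where $\sigma$ ranges over the shapes of length $|\sigma|\le2t^t$. In $G_N$, an $O(1/N)$ fraction of the traces of each such shape are not fresh. A bad trace survives in $G'$ with probability $p^{|\sigma|}$. So $\mathbf E[B]=O(1/N)$, and $B\le N^{-2/3}$ with probability $1-o(1)$.

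Fix a balanced $G'$ with $B\le N^{-2/3}$. List the pieces touched by \Explore$(t)$ in order of first appearance. A new piece can be reached only by an edge query or from a heavy vertex of an earlier piece. So the list is a trace with distinct pieces. If the output contains a member of $\HH$, this trace is bad, by Lemma~\ref{lem:trace}.

Consider a particular trace of shape $\sigma$. There are $O(1)$ choices for the queries at which its pieces first appear. By (B1), a query at the $i$th anchor hits the $i$th piece with probability $O(1/(pd_{a_i}))$. So the trace occurs with probability $O(1/(p^{|\sigma|}d(\sigma)))$. The total over all bad traces is $O(B)$, which is at most $N^{-1/2}$ for large $N$.
\end{proof}

Fix a balanced $G'$ as in Claim~\ref{cl:blind}. Put $m'=|E(G')|$ and $A=2|E(H)|$, so that $p|\Omega|/2\le m'\le Ap|\Omega|$. Suppose, for a contradiction, that $G'$ contains $p|\Omega|/D$ edge-disjoint copies of members of $\HH$ with at most $s$ edges.

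By pigeonholing and random coloring, we obtain a colored family of copies of one $H'\in\HH$ in which each $x\in V(H')$ is always played by vertices of one role $o(x)\in V(H)$ of the product graph. Its size is at least $\delta_0m'$, where $\delta_0=c/D$ for a constant $c\le1$. Put $o(*)=*$.

Apply Lemma~\ref{lem:reg} in $G'$ with $\lambda=1/(4At^2)$. We get a $\lambda\delta$-regular family $\QQ$ with $|\QQ|\ge\delta m'$, where $\Omega(D^{-O(1)})\le\delta\le1/D$. Let $F'$ be its profile. The next two claims contradict the choice of $(H,F)$.

\begin{claim}
If $\beta$ is small enough, then $(H',F')$ is a hard pair.
\end{claim}

\begin{proof}
Otherwise, by the choice of $t$ and Lemma~\ref{lem:embed}, \Explore$(t)$ finds a member of $\HH$ in $G'$ with probability $\Omega(D^{-O(1)})$. For small $\beta$ and large $N$ this exceeds $N^{-1/2}$, contrary to Claim~\ref{cl:blind}.
\end{proof}

\begin{claim}
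The height of $F'$ is smaller than the height of $F$.
\end{claim}

\begin{proof}
Ranks in this proof are taken in $F$. Suppose that $o(a)$ is light in $F$ or has rank $1$. By \eqref{eq:deg} and (B1), a vertex playing the role $a$ lies in at most $AD$ copies of $\QQ$. Hence $g(x\mid a)\ge1/(AD)>\lambda\delta$ for every $x$, and $a$ is light in $F'$. So if $a$ is heavy in $F'$, then $o(a)$ is heavy in $F$ and has rank at least $2$.

Now let $a$ and $x$ be heavy in $F'$, with $a$ strictly determining $x$. Let $v$ range over the vertices that play the role $a$ in $\QQ$. There are at most $|\Omega|/d_{o(a)}$ of them, and $\sum_vd(v)=|\QQ|$. Each $v$ determines a vertex $x(v)$ of role $x$, and $d(x(v))\le Apd_{o(x)}$ by (B1). Bounding a maximum below by a weighted average, and then using the Cauchy--Schwarz inequality, we get
\[
g(a\mid x)\ \ge\ \frac1{|\QQ|}\sum_v\frac{d(v)^2}{d(x(v))}\ \ge\ \frac{|\QQ|\,d_{o(a)}}{|\Omega|\,Ap\,d_{o(x)}}\ \ge\ \frac{\delta}{2A}\cdot\frac{d_{o(a)}}{d_{o(x)}}.
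\]
On the other hand, $g(a\mid x)\le\lambda\delta<\delta/(2A)$ by regularity. So $d_{o(a)}<d_{o(x)}$, and \eqref{eq:deg} gives $\rk o(a)<\rk o(x)$.

Thus $o$ maps a strict chain of heavy roles of $F'$ to roles of $F$ with distinct ranks, all at least $2$. The claim follows.
\end{proof}

This completes the proof of Lemma~\ref{lem:sparse}.
\end{proof}

\subsection{Completing the proofs of Theorems \ref{thm:dich}(b) and \ref{thm:two}}

\begin{proof}[Proof of Theorem \ref{thm:dich}(b)]
Let $s$ be the largest number of edges of a member of $\HH$. Since $|V(G_N)|\le h|\Omega|=N^{O(1)}$, for every large $n$ we can choose $N=n^{\Omega(1)}$ with $|V(G_N)|\le n$. Take $G'$ from Lemma~\ref{lem:sparse} and a maximal set of edge-disjoint copies of members of $\HH$ in it. Delete every piece that contains an edge of these copies. The resulting graph $G''$ is $\HH$-free, and at most $\eta p|\Omega|$ pieces were deleted, where $\eta=s/D$.

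The graph $G_N$ is $\eps_H$-far from $\HH$-free. Apply Lemma~\ref{lem:ind} to both $G''$ and $G_N$. If $q\le D^{1/7}$, the acceptance probabilities of a $q$-query algorithm on their random relabelings differ by at most
\[
2(h+3)q^2\gamma+q\eta=o(1).
\]
So a tester needs more than $D^{1/7}=n^{\Omega(1)}$ queries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
One direction follows from Theorem~\ref{thm:nec}. For the other, let $\HH$-freeness be semi-subgraph-free and testable with two-sided error. By Theorem~\ref{thm:char} it suffices to show that $\HH$ has no hard pair. Suppose it has one, and take $(H,F)$ of minimum height as above. Let the tester make $q$ queries for $\eps_H$. Put $\eps_1=1/(100q|E(H)|)$ and $s=s(\eps_1)$, and take $G'$ from Lemma~\ref{lem:sparse}.

Delete from $G'$ the edges of a maximal set of edge-disjoint copies of members of $\HH$ with at most $s$ edges. For large $N$, the remaining graph has an edge but no witness with at most $s$ edges. So deleting at most $\eps_1|E(G')|$ further edges makes it $\HH$-free. Deleting all pieces that contain a deleted edge gives an $\HH$-free graph $G''$, with $\eta\le s/D+1/(50q)$. By Lemma~\ref{lem:ind}, the acceptance probabilities on $G''$ and $G_N$ differ by at most $\frac1{50}+o(1)$, a contradiction.
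\end{proof}

\begin{remark}[Stronger oracles]\label{rem:degree}
Pad the graphs above to $n\ge N|V(G_N)|$ vertices. With probability $1-O(q/N)$, every query at a vertex not seen before then hits an isolated vertex. So Theorem~\ref{thm:dich}(b) also holds when arbitrary vertices may be queried.

For one-sided error we may further allow degree queries and queries for the $i$th neighbor. Order the adjacency lists of $G_N$ at random. With probability $1-O(q^2/N)$, the touched pieces form a fresh trace, and their union lies in $U(H,F)$. Attach pendant edges to its heavy vertices until their degrees are as in $G_N$. The result still lies in $U(H,F)$, because a heavy role determines none of its neighbors in $H$. For $q=o(\sqrt N)$ this gives an $\HH$-free graph on $n$ vertices consistent with all answers, so the tester must accept.
\end{remark}

\section{Extending the analysis to restricted classes of graphs}\label{sec:hosts}

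A promise about the input restricts the profiles that can occur.

\begin{lemma}\label{lem:comp}
Let $\QQ$ be a $\theta$-regular family and let $x,y\in V(H)$ be distinct. Suppose that the graph with edges $Q(x)Q(y)$, $Q\in\QQ$, is $d$-degenerate, and that $\theta<1/(2d)$. Then one of $x,y$ determines the other.
\end{lemma}

\begin{proof}
Orient this graph with out-degrees at most $d$. For at least half of the copies the edge points the same way, say from $Q(x)$ to $Q(y)$. Guessing a random out-neighbor shows that $g(y\mid x)\ge1/(2d)>\theta$.
\end{proof}

Call a profile \emph{sparse} if every edge of $H$ has a light end.

\begin{theorem}\label{thm:deg}
Let $\HH$ be finite. If no hard pair for $\HH$ has a sparse profile, then $\HH$-freeness is testable on $d$-degenerate graphs with one-sided error and $\operatorname{poly}(d/\eps)$ queries. Otherwise, for some $d$ and $\eps$, it requires $n^{\Omega(1)}$ queries on $d$-degenerate graphs, even with two-sided error.
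\end{theorem}

\begin{proof}
By Lemma~\ref{lem:comp} and condition (ii), a $\theta$-regular family in a $d$-degenerate graph has a sparse profile when $\theta<1/(2d)$. The upper bound follows as in Theorem~\ref{thm:dich}(a), with $\lambda=1/(4dt^2)$.

For the lower bound, let $(H,F)$ have minimum height among the hard pairs with a sparse profile. Then $G_N$ is $(h-1)$-degenerate, since its light vertices have degree less than $h$ and cover all edges. In the proof of Lemma~\ref{lem:sparse} we have $\lambda<1/(2h)$, so the profile $F'$ is sparse as well. Thus Section~\ref{sec:two} applies unchanged.
\end{proof}

Let $\nabla_r(G)$ be the largest ratio $|E(J)|/|V(J)|$ over the graphs $J$ such that $G$ contains a subdivision of $J$ with all paths of length at most $r$. We use the following known dichotomy \cite{NO}. A subgraph-closed class is either \emph{nowhere dense}, and then $\nabla_r(G)\le n^{o(1)}$ on the class for each fixed $r$, or there is $r\ge0$ such that it contains every complete graph with each edge subdivided exactly $r$ times.

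\begin{theorem}\label{thm:nd}
For every pattern $H$ and every $\nabla\ge1$, $H$-freeness is testable with one-sided error and $\operatorname{poly}(\nabla/\eps)$ queries on graphs with $\nabla_h(G)\le\nabla$.

Consequently, on a nowhere dense class, $H$-freeness has an $n^{o(1)}$-query tester for every fixed $H$ and $\eps$. On every other subgraph-closed class, $H$-freeness requires $n^{\Omega(1)}$ queries for some cycle $H$ and some $\eps$, even with two-sided error.
\end{theorem}

\begin{proof}
Choose $t\ge2$ so that every unfolding of $H$ that contains $H$ does so within some $U_T$ with at most $t$ nodes in $T$. Let $G$ be $\eps$-far from $H$-free, and apply Lemma~\ref{lem:reg} with $\lambda=1/(8\nabla t^2)$ to a colored family of $\Omega(\eps m)$ copies. Let $\QQ$ be the resulting family and $F$ its profile. By Lemma~\ref{lem:embed}, it suffices to show that $U(H,F)$ contains $H$.

Suppose that $x$ and $y$ are joined by a path in $H$ whose inner vertices, if any, determine both $x$ and $y$. For each pair $Q(x)Q(y)$ take this path in one copy. The paths for different pairs are internally disjoint. So the graph of pairs has a subdivision in $G$ with paths of length at most $h$, and it is $2\nabla$-degenerate. By Lemma~\ref{lem:comp}, one of $x,y$ determines the other.

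Call a vertex of a set $S\subseteq V(H)$ a \emph{base} of $S$ if all vertices of $S$ determine it. We show by induction that every path $v_0\dots v_k$ in $H$ has a base. This is clear for $k=0$. Let $b$ and $b'$ be bases of $v_0\dots v_{k-1}$ and $v_1\dots v_k$. If $b\ne v_0$, then $b$ determines $b'$, and $b'$ is a base of the whole path. The case $b'\ne v_k$ is symmetric. Otherwise all inner vertices determine both ends, and by the previous paragraph one of the ends is a base.

It follows that every connected set $S$ has a base. Take $x\in S$ that strictly determines no vertex of $S$. For $y\in S$, the base of a path from $x$ to $y$ within $S$ determines $x$, and so $y$ determines $x$.

Now let $S$ be connected, and let $R$ be a component of the forest induced in $\TT_H$ by the nodes with roles in $S$. We show by induction on $|S|$ that the image of $R$ contains a role-preserving copy of $H[S]$. Let $x$ be a base of $S$. All nodes of role $x$ in $R$ are merged into one vertex, which is adjacent to the image of every node of $R$ whose role is a neighbor of $x$. For each component $S'$ of $H[S]-x$, apply the induction hypothesis to a component of the nodes of $R$ with roles in $S'$. Together these give the copy of $H[S]$. Taking for $S$ the components of $H$ proves the upper bound.

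For the lower bound, suppose the class contains the $r$-subdivision of every complete graph. Given any $G$, subdivide each edge $r$ times, and add $r$ isolated vertices for each non-edge. The result lies in the class and has $O(n^2)$ vertices. Each query to it can be answered with at most one query to $G$. It is $C_{3(r+1)}$-free if $G$ is triangle-free, and $\eps/(r+1)$-far from $C_{3(r+1)}$-free if $G$ is $\eps$-far from triangle-free. Now apply Theorem~\ref{thm:dich}(b) to $\HH=\{K_3\}$.
\end{proof}

\begin{remark}[Dispensing with edge queries]\label{rem:original}
The upper bounds in Theorems~\ref{thm:deg} and~\ref{thm:nd} also hold in the model of \cite{CS}, where the tester samples vertices instead of edges and distance is measured in units of $n$. In a $d$-degenerate graph, at most $\eps n/2$ edges have both ends of degree greater than $\Delta=4d^2/\eps$. Choose the copies of $H$ among the other edges. Each of these edges is hit with probability at least $1/(n\Delta)$ by choosing a random vertex and a random neighbor. The proof of Lemma~\ref{lem:embed} uses edge queries only through a lower bound on this probability, so only a polynomial factor is lost. In particular, we recover the testability of $H$-freeness in planar graphs \cite{CS} and in classes of bounded expansion \cite{HKMPV}.
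\end{remark}

\section{Conclusions}

In planar graphs, one-sided testability amounts to the existence of small forbidden subgraphs. In general graphs exactly one more condition is needed: the forbidden subgraphs must survive unfolding. For finitely many forbidden subgraphs this condition is decidable, and it separates $\operatorname{poly}(1/\eps)$ queries from $n^{\Omega(1)}$ queries for both kinds of error.

Three questions remain. The first is to characterize two-sided testability for properties that are not semi-subgraph-free; this includes the corresponding open problem for bounded degree graphs. The second is to find the analogue of unfoldings when the tester may ask whether two given vertices are adjacent. The third is to determine the exponents in Theorem~\ref{thm:dich}, which we made no attempt to optimize.

\end{document}
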